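\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem*{Corollary*}{Corollary}
\newtheorem*{Question*}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}^2}
\newcommand{\Haus}{\mathscr{H}^2}
\newcommand{\Leb}{\mathscr{L}^3}
\newcommand{\U}{\mathbf{U}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\claim}[2]{\medskip\noindent Claim #1: \emph{#2}\par\medskip}

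\title{Uniqueness of the Wulff shape among embedded surfaces of constant
anisotropic mean curvature with at most one end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every smooth elliptic norm on $\R^3$, we show that boundaries of Wulff shapes
are the only connected, properly embedded surfaces with nonzero constant
anisotropic mean curvature, finite genus and at most one end. No reflection
symmetry of the norm is required.
\end{abstract}

\section{Introduction}

By Alexandrov's theorem \cite{Ale}, a compact connected embedded surface of
constant mean curvature in $\R^3$ is a round sphere. Meeks \cite{Mee} discovered
that compactness can be traded for a topological condition: a connected, properly
embedded surface with nonzero constant mean curvature and finite genus cannot have
exactly one end. His work is the starting point of the structure theory of
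Korevaar, Kusner and Solomon \cite{KKS}. Both topological hypotheses are needed,
since cylinders have two ends and the periodic surfaces of Lawson \cite{Law} have
one end and infinite genus.

If area is replaced by an elliptic surface energy $\int F(\nu)\ud\Haus$, the role
of the ball is taken by the Wulff shape of $F$. The compact theory is well
understood. He, Li, Ma and Ge \cite{HLMG} proved the analogue of Alexandrov's
theorem by the method of Montiel and Ros \cite{MR}. De Rosa, Kolasi\'nski and
Santilli \cite{DKS} extended it to sets of finite perimeter whose reduced boundary
is almost closed; see \cite{DM} for the area functional and \cite{San} for almost
critical points. Much less is known about noncompact surfaces. G\'alvez, Mira and
Tassi \cite{GMT} proved Meeks' theorem for Wulff shapes that are invariant under
three linearly independent reflections. As far as we know, the following question
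has remained open.

\begin{Question*}
Does Meeks' theorem hold for anisotropies without planes of symmetry?
\end{Question*}

The symmetry assumption is tied to the method. The proofs in \cite{Mee,KKS,GMT}
rest on a height estimate for compact embedded pieces with planar boundary, and
this estimate comes from Alexandrov reflection. For a general norm no reflection
preserves the equation.

We answer the question affirmatively for all smooth elliptic norms (see
Theorem~\ref{main}, and Section~\ref{prel} for the notation).

\begin{Theorem*}
Suppose $F$ is a smooth elliptic norm on $\R^3$ and $\Sigma\subseteq\R^3$ is a
connected, properly embedded surface with nonzero constant $F$-mean curvature.
If $\Sigma$ has finite genus and at most one end, then $\Sigma$ is the boundary of
a Wulff shape.
\end{Theorem*}

No bound on the curvature or on the area growth of $\Sigma$ is assumed. The case of
genus zero reads as follows.

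\begin{Corollary*}
A simply connected, properly embedded surface in $\R^3$ with nonzero constant
$F$-mean curvature is the boundary of a Wulff shape.
\end{Corollary*}

As in \cite{DKS}, our integrands are even. The theorem of \cite{GMT} also covers
some integrands that are not even, and we do not settle the general case of such
integrands.

Our substitute for reflection is the idea of \cite{DKS}: sweep out the mean convex
side by anisotropic normal segments, and read the equality case of the resulting
Heintze-Karcher inequality from the distance function, which remains meaningful
when the boundary degenerates. On a noncompact surface both sides of the
inequality are infinite, but their difference defines a nonnegative measure. We
show that on a surface with one end this measure would have to grow exponentially
and, at the same time, at most polynomially. Quantitative versions of the
Montiel-Ros argument for compact hypersurfaces appear in \cite{JN}. The sources of
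the other ideas we use are indicated where they occur.

The paper is arranged as follows. Section~\ref{prel} collects the first variation
formula and some facts on perturbations of the Wulff shape. In Section~\ref{def}
we introduce the Heintze-Karcher deficit. In Section~\ref{gap} we prove that a
region of small deficit contains an almost complete Wulff shape, and that this
cannot happen on a surface of finite genus with one end. In Section~\ref{width} we
show that the mean convex side of a surface of finite topology looks like a tree
at large scale. The main theorem is proved in Section~\ref{secmain}.

\section{Preliminaries}\label{prel}

\subsection*{Notation}
We write $\U(x,r)$ and $\B(x,r)$ for open and closed Euclidean balls, and $\diam$
for the Euclidean diameter. Surfaces are smooth and have no boundary. An embedded
surface is \emph{properly embedded} in an open set if it is relatively closed in
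it. Homology has integer coefficients. The letters $c$ and $C$ denote positive
constants that may change from line to line.

A connected orientable surface with finite genus and one end is a closed surface
with one point removed. Hence it is an annulus outside a compact set, and every
$1$-cycle in this annulus bounds in the surface.

\subsection*{Anisotropic integrands and mean curvature}

\begin{Definition}
A \emph{smooth elliptic norm} is a norm $F$ on $\R^3$, of class
$\mathscr{C}^\infty$ away from the origin, such that $\D^2F(\nu)$ is positive
definite on $\nu^\perp$ for all $\nu\in\Sph$. We fix such an $F$, denote its dual
norm by $F^*$, and set
\[
W=\{x: F^*(x)\le 1\},\qquad a=\max\{|x|:x\in W\}.
\]
A \emph{Wulff shape} is a set $y+rW$ with $y\in\R^3$ and $r>0$.
\end{Definition}

\begin{Remark}\label{dual}
The norm $F^*$ is also smooth and elliptic. The map $\grad F$ is a diffeomorphism
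from $\Sph$ onto $\partial W$, and $\nu$ is the exterior normal of $W$ at
$\grad F(\nu)$. For $\nu,e\in\Sph$ we have $|\nu\cdot\grad F(e)|\le F(\nu)$, with
equality exactly when $\nu=\pm e$.
\end{Remark}

\begin{Definition}
Given a surface with unit normal $\nu$, let $h(v,w)=\D\nu(v)\cdot w$ and
$N=\grad F\circ\nu$. The map $\D N=\D^2F(\nu)\circ\D\nu$ is an endomorphism of the
tangent plane with real eigenvalues $\kappa_1\le\kappa_2$. The \emph{$F$-mean
curvature} is $H_F=\kappa_1+\kappa_2$. Boundaries of regions are oriented by the
exterior normal, so that $H_F=2$ on $\partial W$.
\end{Definition}

\begin{Remark}\label{comparison}
If one smooth region is contained in another and their boundaries touch, then at
the contact point the $F$-mean curvature of the smaller region is at least that of
the larger one. If both boundaries have $H_F=2$ near that point, then they
coincide near it, by the strong maximum principle.
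\end{Remark}

A connected, properly embedded surface divides $\R^3$ into two components, and
reversing the normal changes the sign of $H_F$. After a dilation we may therefore
work in the following setting, which is in force for the rest of the paper.

\begin{Definition}\label{setting}
$\Sigma\subseteq\R^3$ is a connected, properly embedded surface, $\Omega$ is a
component of $\R^3\setminus\Sigma$ with exterior normal $\nu$, and $H_F=2$ on
$\Sigma$. We set $M=\Omega\cup\Sigma$ and
\[
\mu(A)=\int_{A\cap\Sigma}F(\nu)\ud\Haus\qquad\text{for Borel sets $A\subseteq\R^3$}.
\]
For $x\in M$ and $r>0$, we let $K(x,r)$ be the component of $M\cap\U(x,r)$
containing $x$. For a vector field $X$ along $\Sigma$ we put
$\Div_FX=F(\nu)\Div_\Sigma X-\nu\cdot\D X(N^\top)$, where $N^\top=N-F(\nu)\nu$.
\end{Definition}

Note that $\Div_F x=2F(\nu)$ for the position field, and that
\begin{equation}\label{product}
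\Div_F(\psi V)=\psi\Div_FV+\nabla^\Sigma\psi\cdot\bigl(F(\nu)V-(\nu\cdot V)N\bigr),
\end{equation}
where the vector in parentheses is tangent to $\Sigma$. The second statement of
the next lemma is the anisotropic form of the balancing formula of \cite{KKS}.

\begin{Lemma}
If $X:M\to\R^3$ is locally Lipschitz with compact support, then
\begin{equation}\label{fv}
\int_\Sigma\Div_FX\ud\Haus=2\int_\Omega\Div X\ud\Leb.
\end{equation}
If a $1$-cycle $\gamma$ bounds in $\Sigma$, then
\begin{equation}\label{force}
\int_\gamma (x-N)\times\mathrm{d}x=0.
\end{equation}
\end{Lemma}

\begin{proof}
The derivative of $F(\nu)$ in a tangent direction $v$ is $h(N^\top,v)$. Hence the
tangent field $F(\nu)X-(\nu\cdot X)N$ has divergence $\Div_FX-2\nu\cdot X$, and
\eqref{fv} follows from the divergence theorem on $\Sigma$ and in $\Omega$. The
exterior derivative of $(x-N)\times\mathrm{d}x$ is $(2-H_F)\nu$ times the area
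form. This gives \eqref{force}.
\end{proof}

\subsection*{Perturbations of the Wulff shape}

\begin{Remark}\label{radial}
For $\varphi:\partial W\to\R$ small in $\mathscr{C}^2$, let
\[
W_\varphi=\{sp: p\in\partial W,\ 0\le s\le 1+\varphi(p)\}.
\]
The $F$-mean curvature of $\partial W_\varphi$ at $(1+\varphi(p))p$ equals
\[
2-J\varphi(p)+O(\|\varphi\|_{\mathscr{C}^2}^2),
\]
where $J$ is a linear second order operator on $\partial W$ with smooth
coefficients and positive definite principal part. These sets will serve as
barriers.
\end{Remark}

\begin{Remark}\label{support}
We extend functions on open subsets of $\Sph$ by positive $1$-homogeneity, and
write $r_u(\nu)$ for the restriction of $\D^2u(\nu)$ to $\nu^\perp$. If $r_F+r_u$ is
positive definite, then $\nu\mapsto\grad(F+u)(\nu)$ parametrizes a surface with
normal $\nu$ and $H_F=\tr(r_F(r_F+r_u)^{-1})$. Thus $H_F=2$ is equivalent to
\begin{equation}\label{supporteq}
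\cof(r_F+r_u):r_u=0 .
\end{equation}
The linearized operator $Lu=\cof(r_F):r_u$ is elliptic and annihilates linear
functions. The integral $\int_{\Sph}w\,\cof(r_u):r_v\ud\Haus$ is symmetric in
$u,v,w$, being a multiple of a mixed volume (cf.~\cite{Sch}). In particular $L$ is
formally self-adjoint. Evaluating on an orthonormal frame, one finds that the
exterior derivative of $\grad u\times\mathrm{d}(\grad F)$ is $(Lu)\,\nu$ times the
area form of $\Sph$.
\end{Remark}

\begin{Lemma}\label{removable}
Suppose $\nu_1,\ldots,\nu_m\in\Sph$ are distinct, $v$ is bounded below on
$\Sph\setminus\{\nu_1,\ldots,\nu_m\}$ and solves $Lv=0$ there, and
\[
\int_{\Gamma_i}\grad v\times\mathrm{d}(\grad F)=0
\]
for a small circle $\Gamma_i$ around each $\nu_i$. Then $v(\nu)=b\cdot\nu$ for some
$b\in\R^3$.
\end{Lemma}

\begin{proof}
Near $\nu_i$ the function $\nu\cdot\nu_i$ is a positive solution, and adding a
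multiple of it makes $v$ positive. By B\^ocher's theorem on isolated singularities
of positive solutions (cf.~\cite{GS}), $v$ is integrable near $\nu_i$ and $Lv$ is
there a multiple $c_i$ of the Dirac mass at $\nu_i$. Let $\chi$ be smooth, equal to
$1$ near $\nu_i$, and compactly supported in the small disc bounded by $\Gamma_i$.
Stokes' theorem for the smooth function $(1-\chi)v$ on this disc gives
\[
0=c_i\nu_i-\langle L(\chi v),\nu\rangle=c_i\nu_i,
\]
because $L$ is self-adjoint and annihilates the components of $\nu$. So $v$ extends
to a smooth solution on $\Sph$.

The last step is classical. The equation $Lv=0$ says that $r_v$ is trace free with
respect to $r_F$. Hence $\det r_v\le0$, with equality only where $r_v=0$. By the
symmetry in \ref{support}, $2\int F\det r_v=\int vLv=0$. Thus $r_v=0$ and $v$ is
linear.
\end{proof}

\subsection*{Regularity}
We use Allard's anisotropic regularity theorem in the following form.

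\begin{Theorem}[{cf.~\cite[The Regularity Theorem, pp.~27--28]{All}}]\label{allard}
Let $S$ and $\Sigma_j$ be surfaces properly embedded in an open set
$O\subseteq\R^3$, with $H_F=2$ on $\Sigma_j$. Suppose that $\Sigma_j\to S$ as
varifolds, with multiplicity one, and that for some $c>0$
\[
\Haus(\Sigma_j\cap\U(x,r))\ge cr^2
\quad\text{whenever $x\in\Sigma_j$, $0<r\le1$ and $\U(x,r)\subseteq O$}.
\]
Then each point of $S$ has a neighbourhood in which, for large $j$, $\Sigma_j$ is
the normal graph of a function over $S$, and these functions tend to zero with all
their derivatives.
\end{Theorem}

Indeed, the density bound gives local Hausdorff convergence. At a small fixed scale
$\Sigma_j$ therefore lies in a thin slab and has area ratio close to one. Allard's
theorem yields uniform $\mathscr{C}^{1,\alpha}$ graphs, and Schauder theory gives
the rest. See \cite{FT,DFT} for recent and more general regularity results.

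\section{The Heintze-Karcher deficit}\label{def}

Here we record the Montiel-Ros computation, in the anisotropic form of
\cite{HLMG,DKS}, as an inequality between measures on $\Sigma$.

\begin{Definition}
For $y\in M$ and $x\in\Sigma$ let
\[
\delta(y)=\min\{F^*(x'-y):x'\in\Sigma\},\qquad
\tau(x)=\sup\{t>0: x-tN(x)+tW\subseteq M\}.
\]
If $y$ has a unique nearest point on $\Sigma$ with respect to $F^*$, we call it
$\xi(y)$.
\end{Definition}

\begin{Lemma}\label{HK}
We have $\delta\le1$ and $0<\tau\le1$, and $\xi$ is defined almost everywhere in
$\Omega$. The formula
\[
\sigma(A)=\mu(A)-3\Leb(\xi^{-1}(A))\qquad\text{for bounded Borel sets $A$}
\]
defines a Radon measure on $\Sigma$, which we call the \emph{deficit}, and
\begin{equation}\label{deficit}
\int_A(1-\tau)^3\ud\mu\le\sigma(A)\le\mu(A).
\end{equation}
If $\Sigma$ is not compact, then $\delta<1$ everywhere.
\end{Lemma}

\begin{proof}
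If $y+tW\subseteq M$ touches $\Sigma$ at $x$, then $y=x-tN(x)$, and comparing second
fundamental forms gives $t\kappa_2(x)\le1$. Since $\kappa_2\ge1$, we get
$\delta\le1$ and $\tau\le1/\kappa_2\le1$. The function $\tau$ is positive and upper
semicontinuous.

The map $(x,t)\mapsto x-tN(x)$ takes $\{0<t\le\tau(x)\}$ onto $\Omega$, and takes
the graph of $\tau$ to a null set. For $0<t<\tau(x)$, strict convexity of $W$ shows
that $x$ is the only nearest point of $x-tN(x)$. The area formula and the
inequality between the arithmetic and geometric means give
\[
\Leb(\xi^{-1}(A))=\int_A\int_0^{\tau}(1-t\kappa_1)(1-t\kappa_2)\ud t\ud\mu
\le\int_A\int_0^\tau(1-t)^2\ud t\ud\mu=\frac13\int_A\bigl(1-(1-\tau)^3\bigr)\ud\mu .
\]
This proves \eqref{deficit}. If $\delta(y)=1$, then $y+\partial W\subseteq\Sigma$ by
\ref{comparison}, so $\Sigma=y+\partial W$ by connectedness.
\end{proof}

In particular, every point of $M$ is joined to $\Sigma$ by a segment in $M$ of
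length at most $a$. Using normal segments on both sides of $\Sigma$ we obtain a
lower density bound.

\begin{Lemma}\label{density}
If $x\in\Sigma$, $0<r\le1$, and $\Sigma'$ is the component of $\Sigma\cap\U(x,r)$
containing $x$, then $\mu(\Sigma')\ge cr^2$, where $c$ depends only on $F$.
\end{Lemma}

\begin{proof}
Choose $c_1=c_1(F)>0$ so small that each $y\in\U(x,c_1r)$ has an $F^*$-nearest point
$x'$ on $\Sigma'$ with $|x'-x|\le r/2$ and $F^*(x'-y)\le r$. The first and second
order conditions at $x'$ give $y=x'-tN(x')$, with $|t|\le r$ and
$1-t\kappa_i(x')\ge0$ for $i=1,2$. Hence
$(1-t\kappa_1)(1-t\kappa_2)\le(1-t)^2\le4$, and the area formula yields
$\Leb(\U(x,c_1r))\le 8r\mu(\Sigma')$.
\end{proof}

\section{Regions of small deficit}\label{gap}

We first describe regions in which the deficit tends to zero. No area bound is
assumed, and no topological hypothesis is needed at this stage.

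\begin{Lemma}\label{compactness}
Suppose $x_j\in M$ and $\sigma(K(x_j,20a))\to0$. Let
\[
K_j=K(x_j,20a)-x_j,\qquad \Sigma_j=K_j\cap(\Sigma-x_j),
\]
and define $f_j$ on $\U(0,20a)$ by $f_j=\delta(x_j+\cdot)$ on $K_j$ and $f_j=0$
elsewhere. Then, along a subsequence, there are $y\in\B(0,3a)$ and a finite set
$P\subseteq\partial W$ such that
\begin{enumerate}
\item[(a)] $f_j$ converges uniformly to a function $f$, and $f(z)=1-F^*(z-y)$ for
$z\in y+W$;
\item[(b)] near each point of $y+(\partial W\setminus P)$, the surfaces $\Sigma_j$
converge smoothly to $y+\partial W$, as in \ref{allard}.
\end{enumerate}
\end{Lemma}

\begin{proof}
Abbreviate $U_r=\U(0,ra)$. Let $\mu_j$ and $\sigma_j$ be the translates of $\mu$ and
$\sigma$, restricted to $\Sigma_j$, and let $\xi_j$ and $\tau_j$ be the translates
of $\xi$ and $\tau$. The boundary of $K_j$ in $U_{20}$ is $\Sigma_j$. If
$z\in K_j\cap U_{19}$, then $z+f_j(z)W\subseteq K_j$, so the nearest points of $z$
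lie on $\Sigma_j$.

The functions $f_j$ are $1$-Lipschitz with respect to $F^*$. We may thus assume that
$e_j=\sup|f_j-f|\to0$ for some $f\le1$. Let $Y=U_{18}\cap\{f=1\}$ and $E=Y+W$.

\claim{1}{If $y\in Y$, then $f=0$ on $y+\partial W$.}

Translate so that $y=0$. The set $Z=\partial W\cap\{f=0\}$ is closed, and it is not
empty because it contains the limit points of the nearest points of $0$. Suppose
$Z\ne\partial W$. Touching $Z$ by a small disc in $\partial W\setminus Z$, we find
$p_1\in Z$ and a smooth function $g$ on $\partial W$ with $g(p_1)=0$,
$\D g(p_1)\ne0$ and $g<0$ on $Z\setminus\{p_1\}$. For large $\Lambda$, Hopf's barrier
$w=e^{\Lambda g}-1$ satisfies $Jw(p_1)>0$.

Choose $\eta_j\downarrow0$ with $e_j=o(\eta_j)$. Let $s_j$ be the least number such
that $W_{\eta_jw-s_j}\subseteq K_j$. We have $s_j\le C\eta_j$, since
$(1-e_j)W\subseteq K_j$. We also have $s_j\ge-Ce_j$, since $w(p_1)=0$ and some point
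within distance $Ce_j$ of $p_1$ is not interior to $K_j$.

The barrier touches $\Sigma_j$ at a point $(1+\eta_jw(q_j)-s_j)q_j$ with
$q_j\in\partial W$. This point is not interior to $(1-e_j)W$, so
\[
s_j\le\eta_jw(q_j)+e_j .
\]
Every limit point of $(q_j)$ lies in $Z$, where $w\le0$. It follows that
$s_j=o(\eta_j)$ and $q_j\to p_1$. By \ref{radial}, the $F$-mean curvature of the
barrier at the contact point is $2-\eta_jJw(p_1)+o(\eta_j)<2$. This contradicts
\ref{comparison} and proves the claim.

\medskip
Claim 1 and the Lipschitz bound give $f(z)=1-F^*(z-y)$ for $y\in Y$ and $z\in y+W$.
They also show that distinct $y,y'\in Y$ satisfy $F^*(y-y')\ge2$, for otherwise
$y+\partial W$ would meet the interior of $y'+W$. So $Y$ is finite, and any two of
the sets $y+W$ have at most one point in common.

\claim{2}{In $U_{14}$ we have $K_j\to E$ in measure and
$\mu_j\to\sum_{y\in Y}F(\nu)\Haus\llcorner(y+\partial W)$ weakly.}

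Compact subsets of the interior of $E$ are contained in $K_j$ for large $j$. Fix
$\varepsilon>0$. By \ref{HK}, the points $z\in K_j\cap U_{15}$ with
$\tau_j(\xi_j(z))<1-\varepsilon$ form a set of measure at most
\[
\tfrac13\mu_j(\{\tau_j<1-\varepsilon\})\le\tfrac13\varepsilon^{-3}\sigma_j(K_j)\to0 .
\]
Almost every other point of $K_j\cap U_{15}$ is within $F^*$-distance $1$ of a point
of $U_{17}$ at which $f_j\ge1-\varepsilon$, namely the end of its normal segment.
Such points are arbitrarily close to $Y$ if $\varepsilon$ is small and $j$ is large.
Hence $K_j\to E$ in measure in $U_{15}$.

Let $y\in Y$ and let $z\ne y$ be interior to $y+W$. A limit point $z'$ of
$(\xi_j(z))$ satisfies $F^*(z'-z)=1-F^*(z-y)$ and $F^*(z'-y)\ge1$. By strict
convexity, $z'$ is the radial projection $\pi(z)$ of $z$ from $y$ onto
$y+\partial W$. For continuous $\varphi$ with compact support in $U_{14}$ we obtain
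\[
\int\varphi\ud\mu_j=\int\varphi\ud\sigma_j+3\int_{K_j\cap U_{15}}\varphi\circ\xi_j\ud\Leb
\longrightarrow3\int_E\varphi\circ\pi\ud\Leb
=\sum_{y\in Y}\int_{y+\partial W}\varphi F(\nu)\ud\Haus .
\]
This proves Claim 2.

\medskip
Each $\Sigma_j$ meets $\B(0,a)$. By \ref{density} the limit measure charges
$\B(0,2a)$, so there is $y\in Y\cap\B(0,3a)$. Let $y+P$ be the set of points at which
$y+W$ touches the other Wulff shapes of $E$. Since $F$ is strictly convex, Claim 2
and Reshetnyak's continuity theorem \cite{Res} give varifold convergence with
multiplicity one near each point of $y+(\partial W\setminus P)$. Now (b) follows
from \ref{density} and \ref{allard}.
\end{proof}

Delaunay surfaces with thin necks have regions of arbitrarily small deficit. Their
necks carry a nonzero force, that is, the integral in \eqref{force} does not vanish
around them. On a surface with one end and finite genus, distant necks carry no
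force. This leads to a uniform lower bound.

\begin{Theorem}\label{gapthm}
If $\Sigma$ has finite genus and exactly one end, then there is $\varepsilon_0>0$
such that
\[
\sigma(K(x,20a))\ge\varepsilon_0\qquad\text{for all $x\in M$}.
\]
\end{Theorem}

\begin{proof}
Otherwise there is a sequence $(x_j)$ as in \ref{compactness}, whose notation we
keep. Let $y_j$ maximize $f_j$ on $y+\frac12W$, and put $\beta_j=1-f_j(y_j)$. Then
$y_j\to y$, $\beta_j\to0$ and
\begin{equation}\label{inscribed}
y_j+(1-\beta_j)W\subseteq K_j .
\end{equation}
By the last statement of \ref{HK} we have $\beta_j>0$ and $|x_j|\to\infty$.

Let $\nu_1,\ldots,\nu_m$ be the normals of $W$ at the points of $P$, and let
$S=\Sph\setminus\{\nu_1,\ldots,\nu_m\}$. By \ref{compactness}(b), the part of
$\Sigma_j$ near any compact subset of $y+(\partial W\setminus P)$ is, for large $j$,
strictly convex and parametrized by
\[
\nu\longmapsto y_j+\grad(F+u_j)(\nu),
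\]
where $u_j\to0$ smoothly on compact subsets of $S$. Fix $\nu_0\in S$ and set
$\varepsilon_j=\beta_j+|u_j(\nu_0)|$.

\claim{1}{Along a subsequence, $u_j/\varepsilon_j$ converges in
$\mathscr{C}^2_{\mathrm{loc}}(S)$ to a function $v(\nu)=b\cdot\nu$ with $b\in\R^3$.}

Let $\nu$ range in a compact subset of $S$. For large $j$, the number
$(F+u_j)(\nu)$ is the maximum of $(x-y_j)\cdot\nu$ over the convex piece of
$\Sigma_j$ near $y+\grad F(\nu)$. This piece contains a point $y_j+t\grad F(\nu)$,
and $t\ge1-\beta_j$ by \eqref{inscribed}. Therefore
\begin{equation}\label{lower}
u_j+\beta_jF\ge0 .
\end{equation}
By \eqref{supporteq} we have $L_ju_j=0$, where $L_ju=\cof(r_F+r_{u_j}):r_u$. The
coefficients of $L_j$ converge locally smoothly to those of $L$, and
$L_j(u_j+\beta_jF)=O(\beta_j)$. Since $S$ is connected, Harnack's inequality bounds
$u_j/\varepsilon_j$ on compact subsets of $S$. By the Schauder estimates, a
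subsequence converges in $\mathscr{C}^2_{\mathrm{loc}}(S)$ to a solution $v\ge-F$ of
$Lv=0$.

Let $\Gamma_i$ be a small circle around $\nu_i$. Since $|x_j|\to\infty$, the
corresponding curve on $\Sigma$ lies in the annular end for large $j$, and so it
bounds in $\Sigma$. On this curve $x-N$ differs from $\grad u_j$ by a constant
vector. Thus \eqref{force} reads
\[
\int_{\Gamma_i}\grad u_j\times\mathrm{d}\bigl(\grad(F+u_j)\bigr)=0 .
\]
We divide by $\varepsilon_j$, pass to the limit and apply \ref{removable}.

\claim{2}{$\beta_j=o(\varepsilon_j)$.}

Put $y_j'=y_j+\varepsilon_jb$. Choose a smooth positive function $w$ on $\partial W$
with $Jw<0$ on the closure of a neighbourhood $Q$ of $P$ in $\partial W$. It
suffices that $w$ have a sufficiently sharp local maximum at each point of $P$. Let
$t_j$ be the least number $t\ge0$ such that $y_j'+W_{-tw}\subseteq K_j$. Then
$t_j\le C\varepsilon_j$ by \eqref{inscribed}.

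If $t_j>0$, the barrier touches $\Sigma_j$ at a point
$z_j=y_j'+(1-t_jw(q_j))q_j$ with $q_j\in\partial W$. Over $Q$ the barrier has
$F$-mean curvature $2+t_jJw+O(t_j^2)<2$, so $q_j\notin Q$ by \ref{comparison}. Hence
$z_j$ lies on the parametrized part of $\Sigma_j$, and its normal $\nu$ stays in a
compact subset of $S$. By Claim 1,
\[
z_j-y_j'=\grad F(\nu)+\grad u_j(\nu)-\varepsilon_jb=\grad F(\nu)+o(\varepsilon_j).
\]
Applying $F^*$ gives $t_jw(q_j)=o(\varepsilon_j)$. In either case
$t_j=o(\varepsilon_j)$, and so $f_j(y_j')\ge1-o(\varepsilon_j)$. The claim follows
from the choice of $y_j$.

\medskip
By Claim 2 we have $|v(\nu_0)|=1$ and, in view of \eqref{lower}, $v\ge0$. A
nonnegative linear function vanishes identically, so we have a contradiction.
\end{proof}

\section{The width of the mean convex side}\label{width}

In this section we show that $M$ can be cut along sets of bounded diameter. The
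first step is a localized Frankel argument \cite{Fra}. Since the curvature of
$\Sigma$ is not bounded, we couple the tangent directions at the two points as in
\cite{IL}.

\begin{Lemma}\label{nonsep}
There is $R_1\ge3a$, depending only on $F$, such that for every $z\in\R^3$ the set
$\U(z,3a)\setminus\Omega$ lies in a single component of $\U(z,R_1)\setminus\Omega$.
\end{Lemma}

\begin{proof}
Take $z=0$ and $R$ large; the constants in this proof depend only on $F$. Suppose
that two components of $\U(0,R)\setminus\Omega$ meet $\U(0,3a)$. Let $P$ be one of
them, and let $P'$ be the union of all the components other than $P$. Both sets are
relatively open and closed in $\U(0,R)\setminus\Omega$. Consider
\[
\Psi(x,y)=F^*(x-y)^{1/2}+\frac{|x|^2+|y|^2}{R}\qquad\text{on $P\times P'$}.
\]
Its infimum is at most $C$. Hence it is attained at a pair $(x,y)$ with
$|x|+|y|\le C\sqrt R$ and $0<s\le C$, where $s=F^*(x-y)$.

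Let $q=\grad F^*(x-y)$, so that $c\le|q|\le C$. The two partial gradients of $\Psi$,
multiplied by $2\sqrt s$, are $q+4\sqrt s\,x/R$ and $-q+4\sqrt s\,y/R$. They do not
vanish when $R$ is large. Therefore $x,y\in\Sigma$ and
\[
q+4\sqrt s\,x/R=\alpha\,\nu(x),\qquad -q+4\sqrt s\,y/R=\beta\,\nu(y)
\]
with $\alpha,\beta\in[c,C]$. In particular,
\begin{equation}\label{mismatch}
|\alpha-\beta|+|\nu(x)+\nu(y)|\le C\sqrt{s/R}.
\end{equation}
Move $x$ and $y$ along geodesics of $\Sigma$ with initial velocities $v$ and $v'$.
Their accelerations are $-h_x(v,v)\nu(x)$ and $-h_y(v',v')\nu(y)$. Since the square
root is concave and $\|\D^2F^*(x-y)\|\le C/s$, the second order condition gives
\begin{equation}\label{second}
\alpha\,h_x(v,v)+\beta\,h_y(v',v')\le\frac Cs|v-v'|^2+\frac CR\bigl(|v|^2+|v'|^2\bigr).
\end{equation}

Let $A(\nu)$ be the nonnegative square root of $\D^2F(\nu)$. Its image is
$\nu^\perp$, it depends smoothly on $\nu\in\Sph$, and $A(-\nu)=A(\nu)$ because $F$ is
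even. For an orthonormal basis $e_1,e_2,e_3$ of $\R^3$ set
\[
v_i=\alpha^{-1/2}A(\nu(x))e_i,\qquad v_i'=\beta^{-1/2}A(\nu(y))e_i .
\]
Then $|v_i-v_i'|^2\le Cs/R$ by \eqref{mismatch}. Summing \eqref{second} over $i$, we
find $4=H_F(x)+H_F(y)\le C/R$. This is false for large $R$.
\end{proof}

For the rest of the section we assume that $\Sigma$ has finite genus and finitely
many ends. The Mayer-Vietoris sequence shows that $H_1(\Sigma)\to H_1(M)$ is onto.
Hence there is a compact, path connected set $M_0\subseteq M$ that carries generators
of $H_1(M)$.

\begin{Definition}\label{metric}
Fix $\ell\ge\max\{40a,2R_1,\diam M_0\}$. For $x,y\in M$ let
\[
\varrho(x,y)=\inf\sum_i\diam\gamma_i ,
\]
where the infimum is over all paths in $M$ from $x$ to $y$ and all their
subdivisions into finitely many subpaths $\gamma_i$ with $\diam\gamma_i\le\ell$. For
$b\in M$ write $\rho_b=\varrho(b,\cdot)$.

A \emph{branch} with base $b$ and level $t>0$ is a component $G$ of
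$M\cap\{\rho_b>t\}$. Its \emph{root} is
\[
R(G)=G\cap\{\rho_b\le t+10\ell\}.
\]
\end{Definition}

\begin{Remark}\label{metricfacts}
The function $\varrho$ is a metric on $M$. It is at least the Euclidean distance and
at most the length of any connecting path in $M$. So $\rho_b$ is proper and locally
Lipschitz, and its gradients in $\Omega$ and along $\Sigma$ have norm at most $1$. A
path connected subset of $M$ with Euclidean diameter at most $\ell$ has
$\varrho$-diameter at most $\ell$. This applies to $M_0$, $K(x,20a)$ and $K(x,R_1)$.

Choosing an almost optimal path in the definition, we can join $b$ to any $x\in M$
by a path all of whose points $z$ satisfy
\begin{equation}\label{geodesic}
\rho_b(z)+\varrho(z,x)\le\rho_b(x)+2\ell .
\end{equation}
A branch $G$ of level $t$ is relatively open in $M$ and path connected. Its frontier
in $M$ is not empty, lies in $\{\rho_b=t\}$, and is contained in the closure of
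$R(G)$.
\end{Remark}

The next argument adapts the passage from filling radius to width of Gromov and
Lawson \cite{GL}.

\begin{Theorem}\label{roots}
There is $D\ge\ell$ such that the root of every branch, whatever its base and level,
has $\varrho$-diameter at most $D$.
\end{Theorem}

\begin{proof}
Let $G$ have base $b$ and level $t$, let $x,y\in R(G)$, and put $m=\varrho(x,y)$.
Define $\Theta=(\rho_b,\rho_x):M\to\R^2$, and give $\R^2$ the maximum norm.

\claim{1}{If a $1$-cycle $\Gamma$ bounds in $M$ and $\Theta(\Gamma)$ has distance at
least $10\ell$ from $p\in\R^2$, then the winding number of $\Theta\circ\Gamma$ about
$p$ is zero.}

Write $\Gamma=\partial T$. After a small deformation, $T$ is a smooth chain in
$\Omega$ and the distance is at least $9\ell$. Choose a smooth map
$\Theta':M\to\R^2$ with $|\Theta'-\Theta|<\ell$. Choose $p'$ with $|p'-p|<\ell$ that
is a regular value of $\Theta'$ and of $\Theta'|\Sigma$. Then
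$\lambda=(\Theta')^{-1}\{p'\}$ is a compact oriented $1$-manifold with boundary on
$\Sigma$. Up to sign, the winding number is the intersection number of $\lambda$
and $T$.

Cut $\lambda$ into arcs of length at most $a$, and join each division point to
$\Sigma$ by a segment in $M$ of length at most $a$. This writes $\lambda$ as a sum of
paths $\lambda_k$ in $M$ with end points on $\Sigma$, where
$\lambda_k\subseteq\U(z_k,3a)$ and $z_k\in\lambda\cap\lambda_k$. With
$U=\U(z_k,R_1)$, excision and the exact sequence of the pair give
\[
H_1(M\cap U,\Sigma\cap U)\cong H_1(U,U\setminus\Omega)\cong\widetilde H_0(U\setminus\Omega).
\]
The class of $\lambda_k$ corresponds to the difference of its end points, which
vanishes by \ref{nonsep}. The group on the left is a direct sum over the components
of $M\cap U$. So $\lambda_k$ bounds, modulo $\Sigma$, in $K(z_k,R_1)$.

By \ref{metricfacts}, $\Theta$ maps $K(z_k,R_1)$ to within $3\ell$ of $p$. Hence
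these sets miss $\Gamma$, and $\lambda$ bounds modulo $\Sigma$ in $M\setminus\Gamma$.
As $T$ lies in $\Omega$ and has boundary $\Gamma$, the intersection number is zero.

\claim{2}{$m$ is bounded by a universal multiple of $\ell$.}

Form a loop $\gamma$ from three paths: one from $b$ to $x$ as in \eqref{geodesic},
one from $x$ to $y$ in $G$, and the reverse of one from $b$ to $y$ as in
\eqref{geodesic}. In coordinates $(s,r)$ on $\R^2$, their images under $\Theta$ lie
respectively in the half-planes
\[
\{s+r\le t+12\ell\},\qquad\{s\ge t\},\qquad\{r-s\ge m-t-12\ell\}.
\]
For the third we used $\rho_x(z)\ge m-\varrho(z,y)$. If $m>24\ell$, the complement of
these half-planes is an open isosceles right triangle with hypotenuse $m-24\ell$.
The half-planes and their pairwise intersections are convex. So $\Theta\circ\gamma$
is homotopic, within their union, to the boundary of the triangle.

The set $\Theta(M_0)$ lies in a square of side $\ell$. If $m/\ell$ is large enough,
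the triangle contains a point $p$ at distance at least $10\ell$ from its boundary and
from this square. Choose a cycle $\gamma_0$ in $M_0$ that is homologous to $\gamma$
in $M$. Then $\Gamma=\gamma-\gamma_0$ bounds in $M$, and $\Theta\circ\Gamma$ has
winding number $\pm1$ about $p$. This contradicts Claim 1.
\end{proof}

\section{Surfaces with one end}\label{secmain}

We can now prove the main theorem. The plan is to estimate the area of a bounded
branch in two ways. Testing the first variation with a dilation bounds the deficit
of the branch by the deficit of its root, up to a constant which \ref{gapthm}
absorbs. Iterating, we find that the area is at least exponential in the diameter.
Testing with fields that vanish on a half-space shows that the area away from the
root is at most cubic in the diameter. These are the fields used for anisotropic
area bounds in \cite{DDH}. Together the two estimates bound the diameter of all
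bounded branches. A surface with one end, however, has arbitrarily large bounded
branches, obtained by moving the base point far out along the end.

\begin{Theorem}\label{main}
Suppose $F$ is a smooth elliptic norm on $\R^3$ and $\Sigma\subseteq\R^3$ is a
connected, properly embedded surface with nonzero constant $F$-mean curvature,
finite genus and at most one end. Then $\Sigma=y+r\,\partial W$ for some
$y\in\R^3$ and $r>0$.
\end{Theorem}

\begin{proof}
For compact $\Sigma$ this is the theorem of \cite{HLMG}. Suppose that $\Sigma$ has
exactly one end, and normalize as in \ref{setting}. Take $\varepsilon_0$ from
\ref{gapthm}, $\ell$ from \ref{metric} and $D$ from \ref{roots}. Roots have
Euclidean diameter at most $D$, and hence volume at most $C$. Constants may now
depend on $F$ and $\Sigma$, but not on the branch, its base or its level.

\claim{1}{There is $\theta\in(0,1)$ such that every bounded branch $G$ with base $b$
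and level $t$ satisfies
\[
\sigma(G\cap\{\rho_b>t+4\ell\})\le\theta\,\sigma(G).
\]}

We may assume that $G'=G\cap\{\rho_b>t+4\ell\}$ is not empty. Define $\varphi=0$ on
$M\setminus G$ and
\[
\varphi=\min\{1,\ \ell^{-1}(\rho_b-t-2\ell)^+\}\quad\text{on $G$}.
\]
This function is locally Lipschitz with compact support. Its gradients are bounded
by $1/\ell$ and vanish almost everywhere outside
\[
A=G\cap\{t+2\ell\le\rho_b\le t+3\ell\}\subseteq R(G).
\]
Fix $z\in R(G)$ and apply \eqref{fv} and \eqref{product} to $X=\varphi\,(x-z)$. Since
$|x-z|\le D$ on $A$, we get
\[
\Bigl|\int\varphi\ud\mu-3\int_\Omega\varphi\ud\Leb\Bigr|\le C\bigl(\mu(A)+1\bigr).
\]
The segment from $y$ to $\xi(y)$ lies in $M$ and has length at most $a<\ell$.
Consequently $\varphi=\varphi\circ\xi$ almost everywhere in $\Omega\setminus R(G)$,
and $\xi^{-1}(A)\subseteq R(G)$. The second fact gives $\mu(A)\le\sigma(A)+C$, and
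the first then gives
\[
\sigma(G')\le\int\varphi\ud\sigma
=\int\varphi\ud\mu-3\int_\Omega\varphi\circ\xi\ud\Leb\le C\bigl(\sigma(A)+1\bigr).
\]

As $G$ is connected, it contains a point $x$ with $\rho_b(x)=t+2\ell$. By
\ref{metricfacts} we have $K(x,20a)\subseteq G\setminus G'$, so
$\sigma(G\setminus G')\ge\varepsilon_0$ by \ref{gapthm}. Therefore
$\sigma(G')\le C\sigma(G\setminus G')$. Since $\sigma(G)$ is finite, the claim
follows with $\theta=C/(C+1)$.

\claim{2}{Every bounded branch $G$ with $\diam G\ge C$ satisfies
$\mu(G)\ge c\exp(c\diam G)$.}

The components of $G\cap\{\rho_b>t+4k\ell\}$ are again bounded branches. Applying
Claim 1 to each of them and summing, we obtain by induction
\[
\sigma(G\cap\{\rho_b>t+4k\ell\})\le\theta^k\sigma(G)\qquad\text{for $k\ge0$}.
\]
A path from $b$ to $x\in G$ crosses the frontier of $G$. By \eqref{geodesic}, $x$ is
thus within distance $\rho_b(x)-t+2\ell$ of this frontier, which has diameter at most
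$D$. So some $x\in G$ satisfies
\[
\rho_b(x)-t\ge\tfrac12(\diam G-D)-3\ell .
\]
Let $k$ be the largest integer with $\rho_b(x)>t+4k\ell+\ell$; it is nonnegative if
$\diam G$ is large. Then $K(x,20a)\subseteq G\cap\{\rho_b>t+4k\ell\}$. By
\ref{gapthm} and \eqref{deficit} we conclude that
$\varepsilon_0\le\theta^k\sigma(G)\le\theta^k\mu(G)$.

\claim{3}{If $G$ is a bounded branch and $z\in R(G)$, then
$\mu(G\setminus\B(z,2D))\le C(\diam G)^3$.}

For $e\in\Sph$ let $X=(e\cdot(x-z)-D)^+\grad F(e)$ on $G$, and $X=0$ on
$M\setminus G$. The frontier of $G$ lies in $\B(z,D)$, so $X$ is locally Lipschitz
with compact support. By \eqref{fv} and \eqref{product},
\[
\int_{\Sigma\cap G\cap\{e\cdot(x-z)>D\}}\omega(\nu,e)\ud\Haus\le2F(e)\Leb(G),
\]
where
\[
\omega(\nu,e)=F(\nu)F(e)-\bigl(\nu\cdot\grad F(e)\bigr)\bigl(e\cdot\grad F(\nu)\bigr).
\]
By \ref{dual}, $\omega\ge0$, and $\omega$ vanishes only for $\nu=\pm e$. If
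$|x-z|>2D$, the directions $e$ with $e\cdot(x-z)>D$ include a spherical cap of radius
$\pi/3$. By compactness, the integral of $\omega(\nu,\cdot)$ over such a cap is at
least $c$, uniformly in $\nu$ and in the cap. Integrating over $e\in\Sph$ proves the
claim.

\claim{4}{There is $L_0$ such that every bounded branch has diameter at most $L_0$.}

Let $L>10D$, and suppose that some bounded branch has diameter greater than $L$.
Whenever possible, replace it by a sub-branch whose level is higher by $4\ell$ and
whose diameter still exceeds $L$. The process stops, because $\rho_b$ is bounded on
the branch. We obtain a bounded branch $G$, with base $b$ and level $t$, such that
$\diam G>L$ while all components of $G\cap\{\rho_b>t+4\ell\}$ have diameter at most
$L$. Each of these components meets $R(G)$. Hence $\diam G\le2L+D$.

Fix $z_0\in R(G)$ and choose $x\in G$ with $|x-z_0|>L/2$. For each $k\ge0$ with
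$\rho_b(x)>t+4k\ell$, let $G_k$ be the branch of level $t+4k\ell$ containing $x$. For
$k\ge1$ choose $z_k\in G_k$ with $\rho_b(z_k)\le t+4k\ell+\ell$. Both $z_k$ and
$z_{k+1}$ lie in $R(G_k)$, and $x$ lies in the root of the last $G_k$. So consecutive
terms of the finite sequence $z_0,z_1,\ldots,x$ are at distance at most $D$. Since
$|x-z_0|>5D$, there is $k$ with
\[
4D<|z_k-z_0|\le5D .
\]
The balls $\B(z_0,2D)$ and $\B(z_k,2D)$ are disjoint. Applying Claim 3 to both $G$
and $G_k$, we get
\[
\mu(G_k)\le\mu(G\setminus\B(z_0,2D))+\mu(G_k\setminus\B(z_k,2D))\le CL^3 .
\]
On the other hand $\diam G_k\ge|x-z_k|\ge L/2-5D$. For large $L$, Claim 2 gives
$\mu(G_k)\ge c\exp(cL)$. The two estimates bound $L$.

\claim{5}{There are bounded branches of arbitrarily large diameter.}

Fix $x_0\in M$ and $s>D$. Since $\Sigma$ has one end, there is a connected subset of
$\Sigma\cap\{\rho_{x_0}>s\}$ whose complement in $\Sigma$ is bounded. Every point of
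$M$ is joined to $\Sigma$ by a segment in $M$ of length at most $a$. It follows that
some branch $G_\infty$ with base $x_0$ and level $s$ has bounded complement in $M$.

Choose $b\in R(G_\infty)$. By \ref{roots}, the frontier of $G_\infty$ lies in
$\{\rho_b\le D\}$. Moreover $\rho_b(x_0)=\rho_{x_0}(b)>s>D$. Let $G$ be the branch
with base $b$ and level $D$ containing $x_0$. It is connected, it misses the frontier
of $G_\infty$, and it contains the point $x_0\notin G_\infty$. Hence
$G\subseteq M\setminus G_\infty$, and $G$ is bounded.

The frontier of $G$ lies in $\B(b,D)$, so $\diam G\ge|b-x_0|-D$. Finally,
$\rho_{x_0}$ is bounded on bounded subsets of $M$ and $\rho_{x_0}(b)>s$. Therefore
$|b-x_0|\to\infty$ as $s\to\infty$, which proves the claim.

\medskip
Claims 4 and 5 contradict each other. So $\Sigma$ cannot have exactly one end.
\end{proof}

\begin{Remark}
A simply connected surface is a sphere or a plane, so the corollary in the
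introduction is a special case of \ref{main}. For the Euclidean norm, the argument
gives a proof of Meeks' one-end theorem that uses no reflection.
\end{Remark}

\end{document}
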